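\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\cyc}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cube}{\mathsf{C}}
\newcommand{\bk}{\mathbf{k}}

\title{Virtual Specialness of Real Hyperbolic Hyperplane Complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

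\begin{document}

\begin{abstract}
Let $M$ be a closed real hyperbolic manifold with virtually special fundamental group, and let $S\subset M$ be a totally geodesic submanifold of codimension two. We prove that $\pi_1(M\smallsetminus S)$ is virtually special, and hence residually finite and linear over $\Z$. This answers a question of Belegradek for all such $M$. Along the way we show that every finite regular cover of $M$ branched over $S$ has virtually special fundamental group, which extends Giralt's theorem on Gromov--Thurston manifolds. The proof uses no totally geodesic hypersurfaces. Instead, we lift walls from Dehn fillings performed in two complementary directions. In variable negative curvature the complement is still residually finite, and it is virtually special exactly when the normal bundle of $S$ is virtually trivial.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact irreducible locally symmetric manifold of nonpositive curvature, and let $S$ be a compact totally geodesic submanifold of codimension two. Belegradek asked whether $\pi_1(M\smallsetminus S)$ is Hopfian, residually finite, or linear \cite[Question~1.7]{Bel12}. In higher rank, Toledo showed that residual finiteness can fail \cite{Tol93}. When $M$ is real hyperbolic, the group is relatively hyperbolic and residually hyperbolic \cite[Theorem~1.1]{Bel12}, but these properties do not supply finite quotients. We answer all three questions when $M$ is real hyperbolic and cubulated. Throughout, a group is \textbf{virtually special} if some finite index subgroup is the fundamental group of a compact special cube complex \cite{HW08}.

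\begin{theorem}\label{T: real}
Let $M$ be a closed real hyperbolic manifold of dimension at least $3$ with virtually special fundamental group, and let $S\subset M$ be a closed embedded totally geodesic submanifold of codimension two. Then $\pi_1(M\smallsetminus S)$ is virtually special. In particular, it is linear over $\Z$, residually finite and Hopfian.
\end{theorem}

Nothing is assumed about the homology class or the normal injectivity radius of $S$. The hypothesis on $M$ holds for arithmetic manifolds of simplest type, and so for all arithmetic manifolds of even dimension, and for the hybrids of Gromov and Piatetski-Shapiro \cite{BHW11}. It also holds for manifolds commensurable with reflection orbifolds \cite{HW10}. It is not known for every closed real hyperbolic manifold, and it fails for complex hyperbolic manifolds of complex dimension at least two \cite{DG05}. We do not settle Belegradek's question in those cases.

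The closest earlier result concerns the branched covers of Gromov and Thurston \cite{GT87}. Giralt proved that cyclic covers of cubulated hyperbolic manifolds, branched over the intersection of two separating totally geodesic hypersurfaces, are again cubulated \cite{Gir17}; see also \cite{AOS24}. Sisto and Viaggi recently studied Gromov--Thurston groups as virtual Dehn fillings of $\pi_1(M\smallsetminus S)$ \cite{SV26}. Our main result requires no hypersurfaces and allows the curvature to vary.

\begin{theorem}\label{T: main}
Let $M$ be a closed connected Riemannian manifold of negative sectional curvature and dimension at least $3$, with $\pi_1M$ virtually special. Let $S\subset M$ be a closed embedded totally geodesic submanifold of codimension two. Let $G=\pi_1(M\smallsetminus S)$, and let $\mu_1,\dots,\mu_m\in G$ be meridians of the components of $S$. Then:
\begin{enumerate}
\item $G/\ncl{\mu_1^{k_1},\dots,\mu_m^{k_m}}$ is hyperbolic and virtually special for all $k_1,\dots,k_m\ge1$;
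\item $G$ is residually finite;
\item $G$ is virtually special if and only if the normal bundle of $S$ becomes trivial on a finite cover of $S$.
\end{enumerate}
\end{theorem}

In a real hyperbolic manifold the normal bundle of $S$ is flat, and hence virtually trivial \cite[Proposition~2.1]{Bel12}. So Theorem~\ref{T: real} follows from part (3). The fundamental group of a finite regular branched cover has finite index in one of the groups in part (1), which gives:

\begin{cor}\label{C: branched}
For $M$ and $S$ as in Theorem~\ref{T: main}, every finite regular cover of $M$ branched over $S$ has virtually special fundamental group.
\end{cor}

Wise's Malnormal Special Quotient Theorem \cite{Wis21} passes specialness from a group to its Dehn fillings. Here we must go the other way, since $\pi_1M$ is a filling of $G$. The preimage in $G$ of a wall stabilizer is usually not finitely generated. Our main observation is that such preimages are exhausted by quasiconvex, or relatively quasiconvex, subgroups. This lets us break the preimage of a wall into well-behaved walls. Walls lifted from one filling cannot detect its kernel, so we use two kinds of filling. One kills powers of the meridians. The other kills subgroups parallel to $S$ and leaves the meridians of infinite order.

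Several of the tools are borrowed. Decomposing the preimage of a wall into tracks goes back to Dunwoody \cite{Dun85}; for cube complexes see Beeker and Lazarovich \cite{BL16}. Lafont and Ruffoni \cite{LR24} proved that hyperbolized manifolds are virtually special by building an improper action and applying a theorem of Groves and Manning \cite{GM23}, and we use that theorem in the same way. Einstein and Ng \cite{EN21} combined relatively quasiconvex wall stabilizers from two different actions to relatively cubulate small cancellation free products.

\subsection{Structure of this paper}
Section~\ref{S: background} collects the results we quote. Section~\ref{S: walls} reduces the problem of lifting walls to a statement about subgroups. In Section~\ref{S: branched} we verify that statement for branched covers, and deduce parts (1) and (2) of Theorem~\ref{T: main}. The components of the branch locus may be arbitrarily close together, so the theory of long fillings does not apply there. Section~\ref{S: long} verifies the statement for long fillings, and Section~\ref{S: horizontal} uses this to build a virtually special filling in which the meridians have infinite order. We cubulate $G$ in Section~\ref{S: cubulate} and finish the proof in Section~\ref{S: conclusion}.

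\section{Background}\label{S: background}

A set on which a group $H$ acts is \textbf{$H$--finite} if it consists of finitely many orbits. A geodesic space is \textbf{$\delta$--hyperbolic} if its triangles are $\delta$--slim. We always take $\delta\ge1$.

\subsection{Quasiconvex sets}
A \textbf{$\lambda$--chain} is a finite sequence of points with consecutive terms at distance at most $\lambda$. The \textbf{$\lambda$--components} of a set $\Lambda$ are the classes of points joined by $\lambda$--chains in $\Lambda$. We use the following form of the local-to-global principle.

\begin{lemma}\label{L: local global}
Given $\delta,\kappa\ge1$, put $\lambda=2\kappa+1$. There is $D=D(\delta,\kappa)$ with the following property. Let $\Lambda$ be a closed subset of a proper $\delta$--hyperbolic space. Suppose that every geodesic of length at most $D$ with endpoints in $\Lambda$ lies in the closed $\kappa$--neighborhood of $\Lambda$. Then every $\lambda$--component of $\Lambda$ is quasiconvex.
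\end{lemma}

\begin{proof}
Join two points of a $\lambda$--component by a $\lambda$--chain $a_0,\dots,a_s$ in $\Lambda$ with $s$ minimal. If $|i-j|\le D/\lambda$, then $d(a_i,a_j)\le D$. Subdivide $[a_i,a_j]$ into segments of length at most $1$ and move the subdivision points to nearest points of $\Lambda$. This gives a $\lambda$--chain with at most $d(a_i,a_j)+1$ steps. By minimality,
\[|i-j|-1\le d(a_i,a_j)\le\lambda|i-j|.\]
If $D$ is large in terms of $\delta$ and $\lambda$, the chain is therefore a quasigeodesic with uniform constants \cite[Chapter~3, Theorem~1.4]{CDP90}. Now apply the Morse lemma.
\end{proof}

\begin{lemma}[Coarse Helly property, see {\cite[Theorem~5.1]{CDV17}}]\label{L: helly}
Given $\delta,\kappa,r$, there is $r'$ such that, for every finite family of $\kappa$--quasiconvex subsets of a $\delta$--hyperbolic space at pairwise distance at most $r$, some point lies within $r'$ of all of them.
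\end{lemma}

We also use two standard facts about a nearest point projection to a quasiconvex set $\Lambda$. It is coarsely Lipschitz, and every geodesic from a point $x$ to $\Lambda$ passes uniformly close to the projection of $x$.

\subsection{Cusped graphs and Dehn filling}
Let $G$ be a finitely generated group with finitely generated subgroups $P_1,\dots,P_m$, which may be finite. Fix a finite generating set of $G$ containing a generating set of each $P_j$. The \textbf{cusped graph} $X$ \cite{GM08} is obtained from the Cayley graph by attaching a \textbf{horoball} to each coset $gP_j$. The horoball has vertices $(p,t)$ for $p\in gP_j$ and integers $t\ge0$, where $(p,0)$ is identified with $p$. A vertical edge joins $(p,t)$ to $(p,t+1)$. For $t\ge1$, a horizontal edge joins $(p,t)$ to $(q,t)$ when $0<d_{P_j}(p,q)\le2^t$. The group $G$ is \textbf{hyperbolic relative to} the $P_j$ if $X$ is hyperbolic. Assume from now on that $X$ is $\delta$--hyperbolic.

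We call $t$ the \textbf{depth} of $(p,t)$, and write $\Lambda_{\le t}$ for the vertices of $\Lambda$ of depth at most $t$. A \textbf{vertical ray} $\{(p,t'):t'\ge t\}$ is geodesic. One vertical ray starts at each vertex of positive depth, and $m$ of them start at each element of $G$. The graph $X$ is locally finite. In particular, for elements of $G$ a bound on their distance in $X$ is equivalent to a bound on their word distance.

A subgroup $H$ is \textbf{relatively quasiconvex} if, for each $t$, the vertices of depth at most $t$ on geodesics with endpoints in $H$ lie in a bounded neighborhood of $H$ \cite[Section~6]{Hru10}. For $\Omega\subset G$, let $\Hull(\Omega)$ consist of the vertices on geodesics with endpoints in $\Omega$, together with all vertical rays starting at those vertices.

\begin{lemma}\label{L: hull}
\leavevmode
\begin{enumerate}
\item A geodesic joining two vertices of a horoball lies within $3\delta$ of the two vertical rays of that horoball that start at these vertices.
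\item $\Hull(\Omega)$ is $4\delta$--quasiconvex.
\item If $H$ is relatively quasiconvex and $\Omega$ is $H$--finite, then $\Hull(\Omega)_{\le t}$ is $H$--finite for all $t$.
\item If $H$ preserves a quasiconvex vertex set $\Lambda\ni1$ and every $\Lambda_{\le t}$ is $H$--finite, then $H$ is relatively quasiconvex.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the two rays are eventually equal or adjacent, and quadrilaterals are $2\delta$--slim. In (2), any two points are joined by five geodesic segments whose vertices lie in the hull. For (3), geodesics with endpoints in $\Omega$ uniformly fellow travel geodesics with endpoints in $H$. So $\Hull(\Omega)_{\le t}$ lies in a bounded neighborhood of $H$, and $X$ is locally finite. For (4), a vertex of depth at most $t$ on a geodesic with endpoints in $H\subset\Lambda$ is within $\kappa$ of $\Lambda_{\le t+\kappa}$, where $\kappa$ is the quasiconvexity constant.
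\end{proof}

\begin{theorem}[{\cite[Theorems~1.4, 1.5 and 9.1]{Hru10}, \cite[Corollary~2.41]{Osi06}}]\label{T: rel qc}
\leavevmode
\begin{enumerate}
\item Undistorted finitely generated subgroups of $G$ are relatively quasiconvex.
\item A relatively quasiconvex subgroup is finitely generated if its intersections with all conjugates of the $P_j$ are.
\item If every $P_j$ is virtually cyclic, then $G$ is hyperbolic and its relatively quasiconvex subgroups are quasiconvex.
\end{enumerate}
\end{theorem}

Normal subgroups $N_j\lhd P_j$ determine the \textbf{filling} $G/\ncl{N_1,\dots,N_m}$. A statement holds for \textbf{sufficiently long} fillings if it holds whenever the $N_j$ avoid some fixed finite subset of $G\smallsetminus\{1\}$. The cusped graph of a filling is formed using the image of the generating set.

\begin{theorem}\label{T: filling}
There is $\delta$ such that, for each finite $\Phi\subset G$, all sufficiently long fillings $G\to G/K$ have the following properties.
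\begin{enumerate}
\item The groups $P_j/N_j$ embed in $G/K$, which is hyperbolic relative to them, and the filling is injective on $\Phi$ \cite{Osi07,GM08}.
\item The cusped graph of $G/K$ is $\delta$--hyperbolic \cite[Proposition~2.3]{AGM09}, \cite[Theorem~A.43]{Ago13}.
\item $K$ is the free product of the groups $tN_jt^{-1}$, where $1\le j\le m$ and $t$ runs over a suitable left transversal of $P_jK$ in $G$ \cite{Sun20}, see also \cite{DGO17}.
\end{enumerate}
\end{theorem}

\subsection{Walls and special groups}\label{SS: walls}
Let $G$ be finitely generated. A \textbf{wall} $W$ is a partition of $G$ into two nonempty \textbf{halfspaces}. Let $\partial W$ be the set of Cayley graph edges joining the two halfspaces, and let $|W|\subset G$ be the set of their endpoints. A \textbf{wall system} is a $G$--finite set $\mc W$ of walls such that each $\Stab(W)$ is finitely generated and $\partial W$ is $\Stab(W)$--finite. A finite subset of $G$ then meets $|W|$ for only finitely many $W\in\mc W$.

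The group $G$ acts on the dual CAT(0) cube complex $\cube(\mc W)$ \cite{Sag95,CN05}, whose hyperplanes correspond to the walls. A vertex $v$ chooses a halfspace $v(W)$ of every wall, and the combinatorial distance between two vertices is the finite number of walls on which they differ. Each $g\in G$ gives the vertex $v_g$ that chooses the halfspaces containing $g$. A subgroup fixing a vertex of $\cube(\mc W)$ also fixes a vertex of $\cube(\mc W')$ for every subsystem $\mc W'\subset\mc W$.

A uniform neighborhood of each $|W|$ is connected, and walls for which these neighborhoods are disjoint do not cross. So $d(|W|,|W'|)$ is uniformly bounded over crossing pairs. The action on $\cube(\mc W)$ is cocompact if the following holds \cite{Sag97}:
\begin{equation}\tag{$\star$}\label{E: helly}
\parbox{0.85\textwidth}{There is $r$ such that, whenever $W_1,\dots,W_s$ pairwise cross, some element of $G$ is within $r$ of every $|W_i|$.}
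\end{equation}
Indeed, there are then finitely many orbits of such families, and a maximal cube is determined by its hyperplanes. By Lemma~\ref{L: helly}, condition \eqref{E: helly} holds when $G$ is hyperbolic and the wall stabilizers are quasiconvex.

We quote five results about virtual specialness.

\begin{theorem}[{\cite[Theorems~A and D]{GM23}}]\label{T: improper}
Let a hyperbolic group act cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilizers. Then the cell stabilizers are quasiconvex. If they are also virtually special, then so is the group.
\end{theorem}

\begin{theorem}[{\cite[Theorem~12.2]{Wis21}, \cite[Corollary~2.8]{AGM16}}]\label{T: msqt}
Let $G$ be hyperbolic, virtually special, and hyperbolic relative to $P_1,\dots,P_m$. There are finite index subgroups $\dot P_j\lhd P_j$ such that every filling by finite index subgroups $N_j\lhd P_j$ with $N_j\le\dot P_j$ is hyperbolic and virtually special.
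\end{theorem}

\begin{theorem}[{\cite[Section~7]{HW08}, \cite{Min06}}]\label{T: separable}
In a hyperbolic virtually special group, quasiconvex subgroups are virtually special, and the product of any two quasiconvex subgroups is closed in the profinite topology.
\end{theorem}

\begin{theorem}[{\cite[Theorem~9.19]{HW08}}]\label{T: double coset}
Let $P$ act freely and cocompactly on a CAT(0) cube complex $Z$. If the hyperplane stabilizers and their pairwise products are closed in the profinite topology of $P$, then $P\backslash Z$ has a finite special cover.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{OR23}, \cite[Theorem~A]{GM22}}]\label{T: reyes}
Let $G$ be hyperbolic relative to $P_1,\dots,P_m$ and act properly and cocompactly on a CAT(0) cube complex. Suppose each $P_j$ preserves a convex subcomplex whose quotient by some finite index subgroup of $P_j$ is compact and special. Then $G$ is virtually special.
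\end{theorem}

\section{Lifting walls from a quotient}\label{S: walls}

\begin{definition}
Let $\pi\colon G\to Q$ be a surjection onto a hyperbolic group, and let $\mc L$ be a conjugation invariant family of finitely generated subgroups of $G$. We say that $\pi$ has \textbf{enough lifts in $\mc L$} if, for every quasiconvex $H\le Q$, each finite subset of $\pi^{-1}(H)$ lies in some $L\in\mc L$ with $L\le\pi^{-1}(H)$.
\end{definition}

\begin{proposition}\label{P: lift walls}
Let $G$ be finitely presented, let $Q$ be hyperbolic and virtually special, and suppose $\pi\colon G\to Q$ has enough lifts in $\mc L$. Then $G$ has a wall system $\mc W$ such that:
\begin{enumerate}
\item every wall stabilizer has a finite index subgroup in $\mc L$, and
\item every subgroup of $G$ with a bounded orbit in $\cube(\mc W)$ has finite image in $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
A finite index normal subgroup of $Q$ acts properly and cocompactly on a CAT(0) cube complex. The induced action of $Q$ on a finite product $Z$ of copies of that complex is proper and has quasiconvex hyperplane stabilizers. Fix a vertex $z\in Z$ and put $z_g=\pi(g)z$. Let $c$ bound the combinatorial distance from $z$ to $z_s$ for the generators $s$ of $G$.

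Let $\Sigma$ be the Cayley $2$--complex of a finite presentation of $G$. Let $E$ be the set of pairs $(e,h)$, where $e$ is an edge of $\Sigma$ with endpoints $g,g'$ and $h$ is a hyperplane of $Z$ separating $z_g$ from $z_{g'}$. Join $(e,h)$ to $(e',h)$ when $e$ and $e'$ lie on a common $2$--cell. This makes $E$ the vertex set of a locally finite graph, and $G$ acts freely on $E$ with finitely many orbits. Call the components of this graph \textbf{tracks}. All pairs in a track $\tau$ have the same hyperplane, which we call the \textbf{label} $h(\tau)$. The group $\Stab(\tau)$ acts freely and cofinitely on the vertices of $\tau$, so it is finitely generated. It lies in $\pi^{-1}(\Stab h(\tau))$.

Fix a hyperplane $h$. The boundary of a $2$--cell traverses edges $e$ with $(e,h)\in E$ an even number of times, and all these pairs lie in one track. So the edges of any nonempty union of tracks labelled $h$ form a $\Z/2$--cocycle on $\Sigma$. As $\Sigma$ is simply connected, this edge set is $\partial W$ for a unique wall $W$.

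Let $\tau_1,\dots,\tau_r$ represent the orbits of tracks. Choose $L_i\in\mc L$ with
\[\Stab(\tau_i)\le L_i\le\pi^{-1}(\Stab h(\tau_i)),\]
and let $W_i$ be the wall determined by $L_i\tau_i$. The set $\partial W_i$ is $L_i$--finite, so $L_i$ has finite index in $\Stab(W_i)$. The translates of the $W_i$ therefore form a wall system $\mc W$ satisfying (1).

Because $\Stab(\tau_i)\le L_i$, the blocks $gL_i\tau_i$, for $1\le i\le r$ and $gL_i\in G/L_i$, partition $E$. Each block has a single label. Suppose $h$ separates $z_x$ from $z_y$. An edge path from $x$ to $y$ traverses edges $e$ with $(e,h)\in E$ an odd number of times. It therefore traverses the edges of some block labelled $h$ an odd number of times, and the wall of that block separates $x$ from $y$. An edge occurs in at most $c$ pairs, so a given wall arises from at most $c$ labels. Hence $d_Z(z_x,z_y)\le c\,d(v_x,v_y)$ in the combinatorial metrics. Since $Q$ acts properly on $Z$, this proves (2).
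\end{proof}

\begin{cor}\label{C: criterion}
Let $\pi\colon G\to Q$ be a surjection of hyperbolic groups with enough lifts in the family of quasiconvex subgroups. If $Q$ is virtually special and every finitely generated subgroup of $\ker\pi$ is virtually free, then $G$ is virtually special.
\end{cor}

\begin{proof}
The wall system of Proposition~\ref{P: lift walls} has quasiconvex stabilizers, so $G$ acts cocompactly on its dual. By Theorem~\ref{T: improper}, each cell stabilizer is quasiconvex and hence finitely generated. It has a finite index subgroup in $\ker\pi$, so it is virtually free. The second assertion of Theorem~\ref{T: improper} now applies.
\end{proof}

\section{The case of branched covers}\label{S: branched}

\begin{notation}\label{N: setup}
Let $M$, $S$, $G$ and $\mu_j$ be as in Theorem~\ref{T: main}, and let $S_j$ be the component of $S$ with meridian $\mu_j$. Rescale $M$ so that its curvature is at most $-1$. Put $\Gamma=\pi_1M$ and $F=\ker(G\to\Gamma)$. For $\bk=(k_1,\dots,k_m)$, let $G_\bk=G/\ncl{\mu_1^{k_1},\dots,\mu_m^{k_m}}$. We write $G_k$ when every $k_j$ equals $k$.

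Let $\mc B$ be the set of components of the preimage of $S$ in the universal cover $\tM$. They are closed and convex, and there is $\varepsilon>0$ such that distinct components are at distance at least $\varepsilon$. For $B\in\mc B$ lying over $S_j$, put $k_B=k_j$. For a subfamily $\mc B_0\subset\mc B$, we write $\tM\smallsetminus\mc B_0$ for the complement of its union.
\end{notation}

\subsection{Branching over a subfamily}
For every $\mc B_0\subset\mc B$, the group $\pi_1(\tM\smallsetminus\mc B_0)$ is free, with a basis consisting of one meridian for each $B\in\mc B_0$. This follows from Morse theory for the distance to a point outside $\bigcup\mc B_0$. The restriction of that function to $B$ has a single critical point, a minimum, and passing it attaches a $1$--handle that links $B$; see \cite[Appendix~B]{Bel12}. In particular, $F=\pi_1(\tM\smallsetminus\mc B)$ has a basis of meridians.

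Fix $\bk$. Let $K(\mc B_0)$ be the quotient of $\pi_1(\tM\smallsetminus\mc B_0)$ by the $k_B$--th powers of the meridians. Thus
\begin{equation}\label{E: free product}
K(\mc B_0)\cong\mathop{\ast}_{B\in\mc B_0}\Z/k_B,\qquad\text{and}\qquad K(\mc B)=\ker(G_\bk\to\Gamma).
\end{equation}
Let $Y(\mc B_0)$ be the metric completion of the regular cover of $\tM\smallsetminus\mc B_0$ with deck group $K(\mc B_0)$. The projection $f\colon Y(\mc B_0)\to\tM$ is a branched cover with local degree $k_B$ over $B$. We call $f^{-1}(\bigcup\mc B_0)$ the \textbf{branch set}. The map $f$ is $1$--Lipschitz, and geodesic segments lift to paths of the same length, which are therefore geodesics. Each component of the branch set maps isometrically onto a member of $\mc B_0$.

The space $Y(\mc B_0)$ is proper, and it is simply connected by van Kampen's theorem. Branching over a convex set preserves upper curvature bounds \cite[Section~4.4]{Gro87}, \cite[Theorem~2.1]{All00}. So $Y(\mc B_0)$ is CAT($-1$), and the components of the branch set are convex. The group $G_\bk$ acts properly and cocompactly on $Y=Y(\mc B)$, and is therefore hyperbolic.

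\subsection{Preimages of convex sets}
A geodesic in $Y$ projects to a path that can turn sharply whenever it touches a member of $\mc B$. This makes it hard to control the preimage in $Y$ of a convex set $U$ directly. We first undo the branching over all components that miss $U$.

\begin{hypotheses}\label{H: convex}
Let $H\le\Gamma$ act cocompactly on a nonempty closed convex set $C\subset\tM$, and let $d_C$ be the distance to $C$. Fix $R>0$, let $U=\{d_C<R\}$, and let $\mc B_0$ be the set of $B\in\mc B$ that meet $U$.
\end{hypotheses}

\begin{lemma}\label{L: flow}
The inclusion $U\smallsetminus\mc B_0\to\tM\smallsetminus\mc B_0$ induces an isomorphism of fundamental groups.
\end{lemma}

\begin{proof}
The function $d_C$ is convex, and it is $C^1$ outside $C$. Given $x\notin U$, take the unit vector at $x$ pointing to a point of $U$. If $x$ lies on some $B\in\mc B_0$, choose that point in $B\cap U$. By convexity, $d_C$ has negative derivative along this vector. Extend it to a smooth unit vector field near $x$ that is tangent to the members of $\mc B_0$ and along which $d_C$ has negative derivative.

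Patch these fields and the zero field on $U$, using a partition of unity on the manifold $H\backslash\tM$. We obtain a bounded $H$--invariant vector field $\xi$, tangent to every $B\in\mc B_0$, along which $d_C$ is nonincreasing, and with $\xi d_C<0$ outside $U$. By cocompactness, $\xi d_C$ is bounded away from zero on each set $\{R\le d_C\le R_1\}$. So the forward flow of $\xi$ preserves both $\tM\smallsetminus\mc B_0$ and $U$, and it carries every compact set into $U$. The inclusion is therefore a weak homotopy equivalence.
\end{proof}

\begin{lemma}\label{L: partial cover}
The set $f^{-1}(U)$ is connected and quasiconvex in $Y(\mc B_0)$.
\end{lemma}

\begin{proof}
Connectedness follows from the surjectivity in Lemma~\ref{L: flow}. Every CAT($-1$) space is $1$--hyperbolic. Let $D=D(1,3)$ be the constant of Lemma~\ref{L: local global}.

\textbf{Claim: there is $R_1\ge R$ such that, if $p$ and $p'$ lie on distinct members $B,B'$ of $\mc B_0$ and $d(p,p')\le D$, then $d_C(p)\le R_1$.}
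Choose $q\in B\cap U$ and $q'\in B'\cap U$. The segments $[p,q]\subset B$ and $[p',q']\subset B'$ pass within a universal distance of the projections of $p$ and $p'$ to the convex set $\overline U$. These projections are at most $D$ apart. So the two segments have initial subsegments whose corresponding endpoints are uniformly close, and whose lengths tend to infinity with $d_C(p)$. In a CAT($-1$) space, the distance between such subsegments tends to zero as their lengths tend to infinity. Since $d(B,B')\ge\varepsilon$, the claim follows.

Put $u=d_C\circ f$, $R_2=R_1+2D$ and $\Lambda=\{u\le R_2\}$. Lifting geodesics that lead to $C$ shows that $\Lambda$ is connected, that it is at finite Hausdorff distance from $f^{-1}(U)$, and that $\{u\le R_2+3\}$ is its closed $3$--neighborhood. By Lemma~\ref{L: local global}, it suffices to prove that $u\le R_2+3$ on each geodesic $\gamma$ of length at most $D$ with endpoints $y,y'\in\Lambda$.

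If $u(y)$ or $u(y')$ is at most $R_1+D$, then $\gamma\subset\Lambda$. So assume that $d_C>R_1$ on the closed $D$--balls about $f(y)$ and $f(y')$. If $\gamma$ misses the branch set, then $f(\gamma)$ is a geodesic, and $\gamma\subset\Lambda$ by convexity.

Suppose $\gamma$ meets two components of the branch set. A subsegment between consecutive components projects to a geodesic from some $B\in\mc B_0$ to some $B'\in\mc B_0$ whose interior misses $\bigcup\mc B_0$. Convexity forces $B\ne B'$, contradicting the claim.

In the remaining case $\gamma$ meets exactly one component $\widetilde B$, lying over $B\in\mc B_0$. Let $p$ be the first point of $\gamma$ on $\widetilde B$, let $b$ be the projection of $f(y)$ to $B$, and let $z\in\widetilde B$ lie over $b$. We check that $[y,z]$ projects to $[f(y),b]$. This is trivial if $y\in\widetilde B$. Otherwise, consider the geodesics from $f(y)$ to the points of $[f(p),b]$. They have length at most $D$ and meet $B$ only at their endpoints. By the claim they meet no other member of $\mc B_0$. Their lifts starting at $y$ thus vary continuously, so they all end on $\widetilde B$, as required.

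Choose $q\in B\cap U$. The segments $[b,f(y)]$ and $[b,q]$ are orthogonal or degenerate. By comparison with the hyperbolic plane, $b$ is within $\log(1+\sqrt2)<1$ of $[f(y),q]$. Hence $u(z)\le R_2+1$. Define $z'$ from $y'$ in the same way. Each of $[y,z]$, $[z,z']$ and $[z',y']$ projects to a geodesic with endpoints in $\{d_C\le R_2+1\}$, so $u\le R_2+1$ on their union. Finally, $\gamma$ lies within $2$ of this union.
\end{proof}

\begin{proposition}\label{P: branched lifts}
The map $\pi\colon G_\bk\to\Gamma$ has enough lifts in the family of quasiconvex subgroups.
\end{proposition}

\begin{proof}
Let $H\le\Gamma$ be quasiconvex, put $\widehat H=\pi^{-1}(H)$, and let $\Phi\subset\widehat H$ be finite. The curvature of $\tM$ is pinched, so $H$ acts cocompactly on the closed convex hull $C$ of an orbit \cite[Proposition~2.5.4]{Bow95}. Fix $y_0\in Y$ off the branch set, and join it by a path to $gy_0$ for each $g\in\Phi\cup\{1\}$. Choose $R$ in Hypotheses~\ref{H: convex} so that these paths project into $U$. Let $\widetilde U$ be the component of the preimage of $U$ in $Y$ that contains $y_0$, and let $L$ be its stabilizer in $\widehat H$. Then $\Phi\subset L$.

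Let $K=K(\mc B)$, and let $K'$ be the kernel of $K\to K(\mc B_0)$. This is the normal closure in $K$ of the meridians of $\mc B\smallsetminus\mc B_0$, so it is normal in $\widehat H$. We have $Y(\mc B_0)=K'\backslash Y$. The group $\widehat H/K'$ acts properly on this space, and coboundedly on $f^{-1}(U)$.

\textbf{Claim: $L\to\widehat H/K'$ is an isomorphism.}
The group $K$ is transitive on the components of the preimage of $U$, so $L$ maps onto $H$. Since $U\smallsetminus\mc B=U\smallsetminus\mc B_0$, the group $L\cap K$ is the image of $\pi_1(U\smallsetminus\mc B_0)$ in $K$. By Lemma~\ref{L: flow}, the composite
\[\pi_1(U\smallsetminus\mc B_0)\longrightarrow K\longrightarrow K(\mc B_0)\]
is onto, and its kernel is normally generated by the $k_B$--th powers of meridians. These already vanish in $K$. So $L\cap K$ maps isomorphically onto $K(\mc B_0)$, which proves the claim.

By Lemma~\ref{L: partial cover} and the \v Svarc--Milnor lemma, $L$ is finitely generated and its orbit map to $Y(\mc B_0)$ is a quasi-isometric embedding. This orbit map factors through the $1$--Lipschitz map $Y\to Y(\mc B_0)$. Hence the orbit map $L\to Y$ is also a quasi-isometric embedding, and $L$ is quasiconvex in $G_\bk$.
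\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: main}, parts (1) and (2)]
By \eqref{E: free product}, finitely generated subgroups of $\ker(G_\bk\to\Gamma)$ are virtually free. Proposition~\ref{P: branched lifts} and Corollary~\ref{C: criterion} give (1).

For (2), let $g\in G$ be nontrivial. If $g\notin F$, then $g$ survives in every $G_k$. If $g\in F$, write it as a reduced word in the basis of meridians. By \eqref{E: free product}, it survives in $G_k$ once $k$ exceeds the absolute value of every exponent in that word. Each $G_k$ is residually finite by (1), so $G$ is too.
\end{proof}

\section{The case of long fillings}\label{S: long}

In this section only, $G$ is any finitely generated group that is hyperbolic relative to subgroups $P_1,\dots,P_m$. Consider normal subgroups $N_j\le N_j'$ of $P_j$, where the $N_j$ may be trivial. Let $Q$ and $Q'$ be the corresponding fillings, and let $\pi\colon Q\to Q'$ be the natural map.

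\begin{proposition}\label{P: long lifts}
If the filling $G\to Q'$ is sufficiently long, then the following holds for every choice of the $N_j$. Let $H\le Q'$ be relatively quasiconvex, and let $\Phi\subset\pi^{-1}(H)$ be finite. There is a relatively quasiconvex $L\le Q$ with $\Phi\subset L\le\pi^{-1}(H)$ such that, for every conjugate $P$ of a peripheral subgroup of $Q$, the group $L\cap P$ is finite or equal to $\pi^{-1}(H)\cap P$.
\end{proposition}

\begin{proof}
Take $\delta$ from Theorem~\ref{T: filling}, put $\kappa=4\delta$, and take $\lambda$ and $D$ from Lemma~\ref{L: local global}. Let $X_G$, $X$ and $X'$ be the cusped graphs of $G$, $Q$ and $Q'$. We require the filling to be long enough that $X$ and $X'$ are $\delta$--hyperbolic, and that $K'=\ker(G\to Q')$ contains no $g\ne1$ with $d_{X_G}(1,g)\le4D$.

The natural maps $X_G\to X$ and $f\colon X\to X'$ preserve depth and do not increase distances, and edge paths lift along them. On vertices they are the quotient maps by the respective kernels. We first note that
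\begin{equation}\label{E: local isometry}
d(f(x),f(y))=d(x,y)\quad\text{if $x$ has depth at most $D$ and $d(x,y)\le D$.}
\end{equation}
Indeed, lift $x,y$ to vertices $\tilde x,\tilde y\in X_G$ at the same distance. If \eqref{E: local isometry} fails, then $d(\tilde x,g\tilde y)<D$ for some nontrivial $g\in K'$. Then $g$ moves $\tilde x$ by at most $2D$, so a conjugate of $g$ moves $1$ by at most $4D$. This was excluded.

Choose a finite set $\Omega\subset Q$ that contains $\Phi\cup\{1\}$ and spans a connected subgraph of the Cayley graph. Put
\[\widehat H=\pi^{-1}(H),\qquad\Lambda'=\Hull(H\pi(\Omega)),\qquad\Lambda=\{\text{vertices }x\in X: f(x)\in\Lambda'\}.\]
The set $\Lambda$ contains every vertical ray that starts in it. By Lemma~\ref{L: hull}(3), each $\Lambda_{\le t}$ is $\widehat H$--finite.

Let $\gamma$ be a geodesic of length at most $D$ with endpoints $x,y\in\Lambda$. If $x$ has depth at most $D$, then $f(\gamma)$ is a geodesic by \eqref{E: local isometry}. It lies within $\kappa$ of $\Lambda'$ by Lemma~\ref{L: hull}(2), and lifting paths shows that $\gamma$ lies within $\kappa$ of $\Lambda$. If $x$ has depth greater than $D$, then $x$ and $y$ lie in one horoball, and the same conclusion follows from Lemma~\ref{L: hull}(1). By Lemma~\ref{L: local global}, the $\lambda$--component $\Lambda_0$ of $\Lambda$ containing $1$ is quasiconvex.

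Let $L$ be the stabilizer of $\Lambda_0$ in $\widehat H$. Any element of $\widehat H$ that carries a point of $\Lambda_0$ into $\Lambda_0$ lies in $L$. Since $\Omega\subset\Lambda_0$, this gives $\Phi\subset L$. It also shows that each $(\Lambda_0)_{\le t}$ is $L$--finite, so $L$ is relatively quasiconvex by Lemma~\ref{L: hull}(4).

Finally, let $P$ be the stabilizer of a horoball $\mathfrak h$, and suppose $L\cap P$ is infinite. Fix $g\in\mathfrak h$ of depth $0$. The geodesics $[g,lg]$ for $l\in L\cap P$ lie in a fixed neighborhood of $\Lambda_0$, and their lengths are unbounded. By Lemma~\ref{L: hull}(1), each contains a point within $3\delta$ of both vertical rays of $\mathfrak h$ from its endpoints. So these geodesics reach arbitrarily large depth in $\mathfrak h$, and $\Lambda_0$ meets $\mathfrak h$. Any two vertical rays of $\mathfrak h$ are eventually equal or adjacent, so $\Lambda\cap\mathfrak h\subset\Lambda_0$. The group $\widehat H\cap P$ preserves $\Lambda\cap\mathfrak h$, and therefore lies in $L$.
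\end{proof}

\section{A special filling that keeps the meridians}\label{S: horizontal}

We return to Notation~\ref{N: setup}. Let $P_j$ be the fundamental group of the unit normal bundle of $S_j$. It is an extension
\[1\to\cyc{\mu_j}\to P_j\to\pi_1S_j\to1.\]
These groups embed in $G$, and $G$ is hyperbolic relative to them. This is due to Belegradek \cite{Bel12} in constant curvature, and to Belegradek and Hruska \cite{BH13} in general.

\begin{hypotheses}\label{H: trivial}
In this section and the next, the normal bundle of $S$ becomes trivial on a finite cover of $S$.
\end{hypotheses}

\begin{lemma}\label{L: splitting}
There is a hyperbolic, virtually special, normal subgroup $A_j\lhd P_j$ such that $P_j^0=\cyc{\mu_j}\times A_j$ is a finite index subgroup of $P_j$.
\end{lemma}

\begin{proof}
By Hypotheses~\ref{H: trivial}, there is a finite index subgroup $P'\lhd P_j$ with $\mu_j$ in its center, and a homomorphism $\eta\colon P'\to\Z$ with $\eta(\mu_j)=1$. Define $\sigma\colon P_j/P'\to\{\pm1\}$ by $g\mu_jg^{-1}=\mu_j^{\sigma(g)}$, and put
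\[\eta'(x)=\sum_{g\in P_j/P'}\sigma(g)\,\eta(gxg^{-1}).\]
Then $\eta'(\mu_j)\ne0$, and conjugation by $P_j$ changes $\eta'$ only by a sign. Let $A_j=\ker\eta'$. It is normal in $P_j$, and $\cyc{\mu_j}\times A_j$ has finite index. The group $A_j$ embeds with finite index in the quasiconvex subgroup $\pi_1S_j\le\Gamma$, so Theorem~\ref{T: separable} applies.
\end{proof}

Fix a finite set $\Xi\subset G\smallsetminus\{1\}$ such that fillings avoiding $\Xi$ are long enough for Theorem~\ref{T: filling} and Proposition~\ref{P: long lifts}. Write the elements of each $\Xi\cap P_j^0$ in the form $\mu_j^ab$ with $b\in A_j$, and fix $k\ge1$ larger than every $|a|$ that occurs. For $l\ge k$, the subgroups $\cyc{\mu_j^l}$ avoid $\Xi$. So $G_l$ is hyperbolic relative to the groups $P_j/\cyc{\mu_j^l}$. It is also hyperbolic and virtually special, by Theorem~\ref{T: main}(1).

Apply Theorem~\ref{T: msqt} to $G_k$ to obtain subgroups $\dot P_j\lhd P_j/\cyc{\mu_j^k}$. As $A_j$ is finitely generated and residually finite, it has a characteristic finite index subgroup $N_j$ that maps into $\dot P_j$ and contains none of the nontrivial elements $b$ above. The normal subgroups $N_j'=\cyc{\mu_j^k}\times N_j$ of $P_j$ then avoid $\Xi$. Put
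\[G^\flat=G/\ncl{N_1,\dots,N_m},\qquad\overline G=G/\ncl{N_1',\dots,N_m'}.\]
The group $\overline G$ is a filling of both $G^\flat$ and $G_k$. By Theorem~\ref{T: msqt}, it is hyperbolic and virtually special.

\begin{proposition}\label{P: flat}
The group $G^\flat$ is hyperbolic and virtually special.
\end{proposition}

\begin{proof}
Its peripheral subgroups $P_j/N_j$ are virtually cyclic. By Theorem~\ref{T: rel qc} and Proposition~\ref{P: long lifts}, $G^\flat$ is hyperbolic and $G^\flat\to\overline G$ has enough lifts in the family of quasiconvex subgroups.

By Theorem~\ref{T: filling}(3), $K'=\ker(G\to\overline G)$ is the free product of the groups $tN_j't^{-1}$, with $t$ running over a transversal of $P_jK'$. Since $N_j\lhd P_j$, every $G$--conjugate of $N_j$ is $K'$--conjugate to one of the groups $tN_jt^{-1}$. So the kernel of $G^\flat\to\overline G$ is a free product of copies of $N_j'/N_j\cong\Z$. It is free, and Corollary~\ref{C: criterion} applies.
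\end{proof}

\section{Cubulating the complement}\label{S: cubulate}

We now lift walls to $G$ from $G^\flat$ and from the groups $G_l$. Let $X$ be the cusped graph of $G$.

\subsection{Rectangular subgroups}

\begin{definition}
A subgroup of $P_j$ is \textbf{rectangular} if it has a finite index subgroup $I\times J$, where $I\le\cyc{\mu_j}$ and $J$ is a quasiconvex subgroup of $A_j$. Let $\mc R$ be the family of relatively quasiconvex $L\le G$ such that $g^{-1}Lg\cap P_j$ is rectangular for all $g\in G$ and all $j$.
\end{definition}

The family $\mc R$ is closed under conjugation and under passage to finite index overgroups. Its members are finitely generated by Theorem~\ref{T: rel qc}(2).

\begin{lemma}\label{L: rectangular}
The maps $G\to G^\flat$ and $G\to G_l$, for $l\ge k$, have enough lifts in $\mc R$.
\end{lemma}

\begin{proof}
Let $\pi$ be one of these maps. We apply Theorem~\ref{T: rel qc}(1) and Proposition~\ref{P: long lifts} with $Q=G$. Finite subgroups are rectangular, and conjugates of quasiconvex subgroups are quasiconvex. So it suffices to show that $\Pi=\pi^{-1}(H)\cap P_j$ is rectangular for every quasiconvex $H$.

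If the target is $G^\flat$, then $N_j\le\Pi$. So $\Pi$ has the finite index subgroup
\[\Pi\cap(\cyc{\mu_j}\times N_j)=(\Pi\cap\cyc{\mu_j})\times N_j.\]
If the target is $G_l$, then $\mu_j^l\in\Pi$, and $\Pi$ has the finite index subgroup $\cyc{\mu_j^l}\times(\Pi\cap A_j)$. The map $\pi$ embeds $A_j$ with finite index in a peripheral subgroup of $G_l$, so $\pi(A_j)$ is quasiconvex. Hence $H\cap\pi(A_j)$ is quasiconvex in $\pi(A_j)$, and $\Pi\cap A_j$ is quasiconvex in $A_j$.
\end{proof}

The group $G$ is finitely presented. Proposition~\ref{P: lift walls} thus provides wall systems $\mc W^\flat$ and $\mc W_l$, for $l\ge k$, with stabilizers in $\mc R$.

\subsection{The dual cube complex}
In this subsection, $\mc W$ is any wall system on $G$ with stabilizers in $\mc R$. For $W\in\mc W$, put $\widehat W=\Hull(|W|)$. By Lemma~\ref{L: hull}, these sets are $4\delta$--quasiconvex. Since there are finitely many orbits of walls, that lemma also gives a function $\rho$ such that
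\begin{equation}\label{E: shallow}
\text{every vertex of $\widehat W_{\le t}$ is within $\rho(t)$ of $|W|$.}
\end{equation}

\begin{proposition}\label{P: cocompact}
The action of $G$ on $\cube(\mc W)$ is cocompact.
\end{proposition}

\begin{proof}
We verify \eqref{E: helly}. In this proof, \emph{close} means within a distance that depends only on $\mc W$. Let $W_1,\dots,W_s$ pairwise cross. The sets $|W_i|$ are pairwise close. By Lemma~\ref{L: helly}, some vertex $x\in X$ lies within a uniform distance $r_1$ of every $\widehat W_i$. If $x$ has depth at most $r_1$, then \eqref{E: shallow} finishes the proof.

Otherwise every $\widehat W_i$ contains a vertex of positive depth in the horoball $\mathfrak h$ containing $x$. After a translation, $\mathfrak h$ is attached along $P=P_j$ for some $j$. By the definition of the hull, some geodesic with endpoints in $|W_i|$ meets $\mathfrak h$. So $\widehat W_i$ contains a point $p_i\in P$.

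\textbf{Claim: for all $i,i'$, some point of $P$ is close to both $|W_i|$ and $|W_{i'}|$.}
Choose close points $a\in|W_i|$ and $a'\in|W_{i'}|$. The horoball $\mathfrak h$ is quasiconvex by Lemma~\ref{L: hull}(1). Projections $z,z'$ of $a,a'$ to $\mathfrak h$ lie in $P$ and are close to each other. The geodesic $[a,p_i]$ passes close to $z$ and has both endpoints in $\widehat W_i$. So $z$ is close to $\widehat W_i$, and by \eqref{E: shallow} it is close to $|W_i|$. In the same way $z'$ is close to $|W_{i'}|$, which proves the claim.

Put $T(W)=\{p\in P: d(p,|W|)\le r_2\}$, using the word metric. By the claim, there is a uniform $r_2$ for which the sets $T(W_i)$ are nonempty and pairwise intersect. Only finitely many walls $W$ have $d(1,|W|)\le r_2$. It follows that the walls with $T(W)\ne\varnothing$ form finitely many $P_j^0$--orbits. It also follows that $p\mapsto p^{-1}W$ takes finitely many values on $T(W)$. So $T(W)$ is a finite union of orbits of the rectangular group $\Stab(W)\cap P$.

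Therefore each $T(W_i)$ is at uniformly bounded Hausdorff distance, in a word metric on $P$, from a product
\[\mu_j^{a_i}I_i\times b_iJ_i\subset\cyc{\mu_j}\times A_j,\]
where the pair of quasiconvex subgroups $(I_i,J_i)$ comes from a fixed finite list. The first factors are pairwise close, and so are the second factors. Apply Lemma~\ref{L: helly} in $\cyc{\mu_j}$ and in $A_j$ separately. This gives a point of $P_j^0$ that is close to every $T(W_i)$, and hence to every $|W_i|$.
\end{proof}

\begin{proposition}\label{P: vertex}
The stabilizer $V$ of a vertex $v$ of $\cube(\mc W)$ is relatively quasiconvex.
\end{proposition}

\begin{proof}
Extend each wall $W$ to the vertices of $X$ by placing $(p,t)$ on the same side as $p$. If an edge of $X$ joins the two sides, then it has an endpoint within $1$ of $\widehat W$. This is clear for Cayley graph edges. For a horizontal edge from $(p,t)$ to $(q,t)$, a path of length at most $2^t$ from $p$ to $q$ in their coset contains a point $p'\in|W|$. The vertex $(p',t)\in\widehat W$ is then equal or adjacent to $(p,t)$.

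For $r\ge0$, define
\[O_r=\{g\in G: d(g,|W|)\le r\text{ for every $W\in\mc W$ with }g\notin v(W)\},\]
using the word metric. This set is $V$--invariant. For $g\in O_r$, the vertices $g^{-1}v$ and $v_1$ differ only on the finitely many walls with $d(1,|W|)\le r$. So $g^{-1}v$ takes finitely many values, and $O_r$ is $V$--finite. Since $v$ and $v_1$ differ on finitely many walls, we may fix $r\ge1$ with $1\in O_r$. Then $V\subset O_r$.

Let $\gamma$ be a geodesic in $X$ with endpoints in $V$, and let $w=(g,t')$ be a vertex of $\gamma$ with $t'\le t$. Suppose $g\notin v(W)$. Consider either of the two subpaths of $\gamma$ running from $w$ to an endpoint. If that endpoint lies in $v(W)$, the subpath changes sides. If not, the endpoint is within $r$ of $|W|$. In both cases the subpath comes within $r$ of $\widehat W$. By quasiconvexity, $w$ is within $r+6\delta$ of $\widehat W$. By \eqref{E: shallow}, $d(g,|W|)\le r'$ for a constant $r'$ that is independent of $\gamma$, $w$ and $W$. Thus $g\in O_{r'}$. As $O_{r'}$ is $V$--finite, it lies in a bounded neighborhood of $V$.
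\end{proof}

\subsection{Making the action proper}

\begin{proposition}\label{P: proper}
For all sufficiently large $l$, the group $G$ acts properly and cocompactly on $\cube(\mc W^\flat\cup\mc W_k\cup\mc W_l)$.
\end{proposition}

\begin{proof}
Let $V$ be a vertex stabilizer of $\cube(\mc W^\flat\cup\mc W_k)$. By Proposition~\ref{P: lift walls}(2), its images in $G^\flat$ and $G_k$ are finite. As $\Gamma$ is a torsion-free quotient of $G_k$, the group $V$ lies in the free group $F$. Any element of $g^{-1}Vg\cap P_j$ has a positive power in $N_j\cap\cyc{\mu_j^k}=\{1\}$. So $V$ meets every conjugate of every $P_j$ trivially. By Proposition~\ref{P: vertex} and Theorem~\ref{T: rel qc}(2), $V$ is finitely generated.

Consider the finite Stallings graph of $V$ with respect to the basis of meridians of $F$. It has no cycle labelled by a power of one basis element, because $V$ contains no nontrivial power of a meridian. So the exponents occurring in reduced words for elements of $V$ are bounded by the number of vertices of this graph. By \eqref{E: free product}, $V$ injects into $G_l$ for all large $l$. By Proposition~\ref{P: cocompact} there are finitely many conjugacy classes of such $V$, so every large $l$ works for all of them.

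For such an $l$, a vertex stabilizer of $\cube(\mc W^\flat\cup\mc W_k\cup\mc W_l)$ lies in one of the groups $V$ and has finite image in $G_l$. It is therefore finite. The action is cocompact by Proposition~\ref{P: cocompact}, and hence it is proper.
\end{proof}

\section{The proof of Theorem~\ref{T: main}}\label{S: conclusion}

Parts (1) and (2) were proved in Section~\ref{S: branched}. It remains to show that $G$ is virtually special exactly when the normal bundle of $S$ is virtually trivial.

\begin{proof}[Proof of Theorem~\ref{T: main}, part (3)]
Assume Hypotheses~\ref{H: trivial}, and let $Z$ be the cube complex of Proposition~\ref{P: proper}. In a proper cocompact cubulation of a relatively hyperbolic group, each peripheral subgroup acts cocompactly on a convex subcomplex \cite[Theorem~1.1]{SW15}. Let $Z_j\subset Z$ be such a subcomplex for $P_j$. The group $P_j^0$ is torsion-free, so it acts freely on $Z_j$.

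Each hyperplane stabilizer for this action has the form $\Stab(W)\cap P_j^0$, and so it is rectangular. Hence every hyperplane stabilizer, and every product of two of them, is a finite union of sets
\[x\,(II'\times JJ')\,y,\]
where $x,y\in P_j^0$, $I,I'\le\cyc{\mu_j}$, and $J,J'$ are quasiconvex in $A_j$. The set $II'$ is a subgroup of $\cyc{\mu_j}$, so it is profinitely closed. The set $JJ'$ is profinitely closed in $A_j$ by Theorem~\ref{T: separable}. So all these sets are closed in $P_j^0$. By Theorem~\ref{T: double coset}, $P_j^0\backslash Z_j$ has a finite special cover. Theorem~\ref{T: reyes} now shows that $G$ is virtually special.

Conversely, suppose $G$ is virtually special. Then $P_j$ has a finite index subgroup that centralizes $\mu_j$ and acts properly by semisimple isometries on a CAT(0) space. In such a finitely generated group, a central infinite cyclic subgroup is virtually a direct factor \cite[Theorem~II.6.12]{BH99}. So some finite index subgroup $P'\le P_j$ centralizes $\mu_j$ and has a homomorphism to $\Z$ that is nonzero on $P'\cap\cyc{\mu_j}$. This extends to a homomorphism $P'\cyc{\mu_j}\to\mathbb Q$ that is nonzero on $\mu_j$.

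Let $S_j'$ be the finite cover of $S_j$ with fundamental group $P'\cyc{\mu_j}/\cyc{\mu_j}$. The normal bundle is orientable over $S_j'$, and the homomorphism shows that its Euler class is torsion. A torsion class in $H^2(S_j';\Z)$ is the Bockstein of a class in $H^1(S_j';\Z/d)$ for some $d$, so it vanishes on a finite cover. An oriented plane bundle with zero Euler class is trivial.
\end{proof}

\end{document}
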